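\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1.3in,bottom=1in,left=1in,right=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\referenza}{}
\newtheorem*{theorem*}{Theorem \referenza}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\delbar}{\bar\partial}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{On complex structures on torus fibrations and Oeljeklaus-Toma manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every oriented affine bundle of tori of even dimension at least four over a closed oriented surface is a complex manifold. The monodromy and the Euler class are arbitrary, and nodal fibres are allowed. As a consequence, Oeljeklaus-Toma manifolds with two real places carry infinitely many deformation classes of balanced complex structures. Moreover, every six-dimensional nilmanifold with metabelian fundamental group is complex, even when it has no invariant complex structure. Finally, $N\times T^2$ is complex for every closed simply connected smooth four-manifold $N$ that is not spin, or is spin with $3|\sigma|\le 2\chi$.
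\end{abstract}

\maketitle

\section*{Introduction}

An Oeljeklaus-Toma manifold $X(K,U)$ is a compact quotient of $\mathbb H^s\times\C^t$, built from a number field $K$ with $s$ real and $t$ complex places and a group of units $U$ \cite{OT}. Angella, Dubickas, Otiman and Stelzig \cite{ADOS}, continuing \cite{Ot,OtT}, determined which of the usual special Hermitian metrics it carries and computed its double complex. Their answers are expressed through the action of $U$ on $\mathcal O_K$, which is topological data. One may therefore ask whether they hold for every complex structure on the same smooth manifold.

For $s=t=1$ they do: by Bogomolov's theorem \cite{Bo,Te}, a surface homotopy equivalent to an Inoue surface is an Inoue surface. In higher dimension, the manifolds of simple type are rigid \cite{APV}, and the further complex structures found by Kanda \cite{Ka} are again of Oeljeklaus-Toma type.

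The question is part of a basic problem of non-K\"ahler geometry: which closed manifolds of real dimension at least six are complex? Yau \cite{Ya} asked whether all almost complex ones are; see also \cite{St}. On solvmanifolds, existence has mostly been studied through left-invariant structures, and many nilmanifolds have none \cite{Sa,GR}.

\medskip

We prove an existence theorem whose hypotheses are purely topological. A \emph{nodal torus fibration} is an affine torus bundle over a closed oriented surface, in which finitely many fibres may degenerate to the product of a nodal elliptic curve and a torus; see Section \ref{subsec:def}.

\renewcommand{\referenza}{\ref{thm:main}}
\begin{theorem*}
Let $\pi\colon M\to C$ be a nodal torus fibration with fibres of dimension $2m\ge4$. Then $M$ admits a complex structure inducing its orientation. If there are no singular fibres, the structure can be chosen to make $\pi$ holomorphic for any given complex structure on the oriented surface $C$.
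\end{theorem*}

This is false for $m=1$: the four-dimensional filiform nilmanifold is a $T^2$-bundle over $T^2$ without complex structures \cite{FGG}.

The first application shows that Bogomolov's theorem has no analogue for Oeljeklaus-Toma manifolds, in any complex dimension $n\geq3$.

\renewcommand{\referenza}{\ref{thm:ot}}
\begin{theorem*}
The smooth manifold underlying an Oeljeklaus-Toma manifold of type $(2,t)$ carries infinitely many deformation classes of complex structures that admit balanced metrics and fibre holomorphically over an elliptic curve. Their Hodge number $h^{0,1}$ is unbounded.
\end{theorem*}

Table \ref{table} compares these structures with the standard one, whose properties are proved or collected in \cite{ADOS}.

\begin{table}[h]
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c|c}
 & {\bfseries Oeljeklaus-Toma} & {\bfseries Theorem \ref{thm:ot}}\\
\hline\hline
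balanced metrics & never & always\\
\hline
strongly Gauduchon metrics & never & always\\
\hline
$h^{0,1}$ & $2$ & arbitrarily large\\
\hline
Fr\"olicher degeneration at $E_1$ & yes & no\\
\hline
$c_1$ modulo torsion & $0$ & non-zero, arbitrarily divisible\\
\hline\hline
\end{tabular}
\medskip
\caption{Complex structures on the smooth manifold $X(K,U)$ of type $(2,t)$.}
\label{table}
\end{table}

The second application concerns nilmanifolds. Of the $34$ real nilpotent Lie algebras of dimension six, exactly $18$ admit a complex structure \cite{Sa}, while $32$ are metabelian.

\renewcommand{\referenza}{\ref{thm:nil}}
\begin{theorem*}
Every six-dimensional nilmanifold with metabelian Lie algebra is a complex manifold. In every even dimension $\ge6$ there are nilmanifolds that admit complex structures but no invariant one.
\end{theorem*}

This settles $14$ of the $16$ remaining algebras. Among them are three of the five algebras of \cite{CG} that have neither an invariant complex structure nor a symplectic form.

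The third application uses singular fibres. A negative Lefschetz singularity is not holomorphic. It becomes so after multiplication by $T^2$, because the orientation of the second factor can be reversed locally. Let $\sigma$ and $\chi$ denote the signature and the Euler characteristic.

\renewcommand{\referenza}{\ref{thm:four}}
\begin{theorem*}
Let $N$ be a closed simply connected smooth four-manifold. Assume that $N$ is not spin, or that $3|\sigma(N)|\le2\chi(N)$. Then $N\times T^2$ is a complex manifold.
\end{theorem*}

For instance, $S^4\times T^2$ and $(\C\PP^2\#\C\PP^2)\times T^2$ are complex, although the first factors are not even almost complex.

The method has limits. It says nothing about Oeljeklaus-Toma manifolds with $s\ne2$, about the two non-metabelian nilpotent algebras of dimension six, or about $(K3\#K3)\times T^2$.

\medskip

The core of the proof is Theorem \ref{thm:runge}, which produces a holomorphically varying complex structure on the fibres of an arbitrary oriented flat real bundle of rank $2m\geq 4$. Several earlier ideas enter.
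\begin{itemize}
\item For trivial monodromy, such families come from twistor lines, as in the examples of Blanchard and Sommese \cite{Bl,So,Ca}. Twistor lines in the period domain of tori are studied in \cite{BI}.
\item Cancelling an error term by grafting many small bubbles is Taubes' idea \cite{Ta}. Donaldson \cite{Do93} and Gournay \cite{Go} used it to prove Runge theorems for instantons and for pseudo-holomorphic maps. Our setting is twisted by monodromy and has a non-compact target, and we give an independent proof by linear analysis.
\item The local models are Kodaira's logarithmic transformation and Mumford's degenerations \cite{Mu}.
\end{itemize}
An explicit family of two-dimensional tori over $\PP^1$ also underlies the complex structure on $S^6$ announced by Alp\"oge in 2026. We use nothing from that construction.

\medskip

Section \ref{sec:class} introduces the fibrations and the grafting operation. Section \ref{sec:runge} proves the approximation theorem, and Section \ref{sec:main} deduces Theorem \ref{thm:main}. Section \ref{sec:appl} contains the three applications.

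\section{The class of nodal torus fibrations}\label{sec:class}

Throughout, $m\ge2$ and $C$ is a closed connected oriented surface.

\subsection{Definition}\label{subsec:def}
An \emph{affine torus bundle} is a smooth fibre bundle with fibre $T^{2m}=\R^{2m}/\Z^{2m}$ and structure group $T^{2m}\rtimes\mathrm{SL}(2m,\Z)$. The first homology groups of the fibres form a local system of lattices $\Lambda$, and we put $V:=\Lambda\otimes\R$. A smooth section over a subset of the base identifies the bundle over that subset with $V/\Lambda$.

We recall the Tate family. Let $\cT$ be the complex surface obtained by gluing the charts $\{(x_j,y_j)\in\C^2:|x_jy_j|<1\}$, $j\in\Z$, through
$$x_{j+1}=y_j^{-1},\qquad y_{j+1}=x_jy_j^2 .$$
Put $q:=x_jy_j$ and $u:=x_jq^j$; neither depends on $j$. Where $q\ne0$, the pair $(q,u)$ identifies $\cT$ with $\{0<|q|<1\}\times\C^*$. The maps $u\mapsto qu$ and $u\mapsto e^{f(q)}u$, with $f$ holomorphic, extend to automorphisms of $\cT$. The quotient $\mathcal E$ of $\cT$ by $u\mapsto qu$ is a Lefschetz fibration over the disc, with smooth fibres $\C^*/q^\Z$ and one nodal fibre.

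A \emph{nodal torus fibration} is a smooth map $\pi\colon M\to C$ from a closed oriented manifold, with a finite subset $\Sigma\subset C$, such that:
\begin{itemize}
\item $\pi$ is an affine torus bundle over $C\setminus\Sigma$;
\item over disjoint discs around the points of $\Sigma$, it is identified with $\mathcal E\times T_0\to\{|q|<1\}$, for some complex torus $T_0$ of dimension $m-1$. The identification preserves the orientations of the total space and of the base, and the affine structure of the smooth fibres.
\end{itemize}

\subsection{Twistor lines}
Let $V$ be a real vector space of dimension $2m$. A subspace $F\subset V_\C$ is \emph{admissible} if $F\oplus\bar F=V_\C$. In that case $V\to V_\C/F$ is a real isomorphism, and it defines a complex structure on $V$. Admissibility is an open condition in the Grassmannian.

For admissible $F$, we call $r\in\Hom(F,\bar F)$ a \emph{twistor direction} if, in some basis $f_1,\dots,f_m$ of $F$,
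$$rf_1=\bar f_2,\qquad rf_2=-\bar f_1,\qquad rf_j=0\quad(j\ge3).$$

\begin{lemma}\label{lem:twistor}
If $r$ is a twistor direction, then $\tau\mapsto\operatorname{graph}(\tau r)$ extends to a holomorphic map $\ell_r$ from $\PP^1$ to the set of admissible subspaces. The tautological bundle has degree $-2$ on $\ell_r$. The twistor directions span $\Hom(F,\bar F)$ over $\C$.
\end{lemma}

\begin{proof}
The graph is spanned by $f_1+\tau\bar f_2$, $f_2-\tau\bar f_1$, $f_3,\dots,f_m$. The first of these vectors and the conjugate of the second have determinant $1+|\tau|^2$ in the basis $f_1,\bar f_2$. Hence the graph is admissible. So is its limit $\langle\bar f_1,\bar f_2,f_3,\dots,f_m\rangle$ at $\tau=\infty$. The tautological bundle is $\mathcal O(-1)^2\oplus\mathcal O^{m-2}$.

The span of the twistor directions is a non-zero $\mathrm{GL}(F)$-invariant subspace of $F^*\otimes\bar F$. This representation is irreducible, being the tensor product of an irreducible holomorphic and an irreducible antiholomorphic one.
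\end{proof}

Let $a$ be a bounded measurable $(0,1)$-form with values in the endomorphisms of a holomorphic bundle on a Riemann surface. We say that $\delbar+a$ \emph{preserves} a Lipschitz subbundle $F$ if it sends local Lipschitz sections of $F$ to $F$-valued forms, almost everywhere.

\begin{lemma}\label{lem:bubble}
Consider the trivial bundle with fibre $F\oplus\bar F$ over $D=\{|z|\le\delta\}$. Let $r$ be a twistor direction, let $R$ be the endomorphism equal to $r$ on $F$ and to $0$ on $\bar F$, and let $c\in\C^*$. Put
$$\psi(z):=\frac{\delta^2}{z}-\bar z,\qquad F'_z:=\ell_r(c\,\psi(z)).$$
Then $F'$ is a smooth subbundle, equal to $F$ over $\partial D$, and preserved by $\delbar+cR\,d\bar z$. Its degree relative to the boundary is $-2$.
\end{lemma}

\begin{proof}
The function $\psi$ vanishes on $\partial D$, and $1/\psi=z/(\delta^2-|z|^2)$ is smooth near $0$. So $\psi$ is a smooth map $D\to\PP^1$, and it induces a map $D/\partial D\to\PP^1$ of degree one. Away from $0$, the bundle $F'$ is spanned by the sections $(1+c\psi R)f$ with $f\in F$. Since $\delbar\psi=-d\bar z$ and $R^2=0$, these are annihilated by $\delbar+cR\,d\bar z$.
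\end{proof}

We refer to the replacement of $F$ by $F'$ as \emph{grafting}. The values of $F'$ lie on the compact curve $\ell_r$, whatever $c$ and $\delta$ are.

\section{Holomorphic subbundles of flat bundles}\label{sec:runge}

In this section $C$ is a compact Riemann surface. Let $B\subset C$ be a finite union of disjoint closed discs, let $P\subset B$ be finite, and let $C'$ be the closure of $C\setminus B$. Let $\cV$ be a holomorphic vector bundle of rank $2m$ on $C$. Near $C'$, we assume that it is identified with $V\otimes_\R\mathcal O$, for a real local system $V$. Thus admissibility makes sense over $C'$.

\begin{theorem}\label{thm:runge}
Let $F_0\subset\cV$ be a smooth subbundle of rank $m$ that is holomorphic near $B$ and admissible over $C'$. Then there are holomorphic subbundles $F\subset\cV$ of rank $m$ that are admissible over $C'$, equal to $F_0$ over $P$, arbitrarily close to $F_0$ uniformly over $B$, and of arbitrarily negative degree.
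\end{theorem}

\begin{proof}
Choose a closed coordinate disc $D_*\subset C\setminus B$. After a deformation through admissible subbundles, we may assume that $F_0$ is constant near $D_*$ in a flat trivialization. Lifting the negative of its second fundamental form, we get a smooth $\End\cV$-valued $(0,1)$-form $a_0$ such that $\delbar+a_0$ preserves $F_0$. We take $a_0$ with compact support in $C\setminus(B\cup D_*)$.

\smallskip
{\em Step 1: There are forms $a_j$ and Lipschitz subbundles $F_j$, preserved by $\delbar+a_j$, such that:
\begin{itemize}
\item $a_j=0$ and $F_j=F_0$ over $B\cup D_*$;
\item $a_j$ is bounded in $L^\infty$ and tends to $0$ weakly;
\item over $C'$, all $F_j$ take values in one compact set of admissible subspaces;
\item $\deg F_j\to-\infty$.
\end{itemize}}

On a curve, $\delbar+a_0$ defines a holomorphic structure, and $F_0$ is a holomorphic subbundle for it. So near any $x\in C\setminus(B\cup D_*)$ there is a $(\delbar+a_0)$-holomorphic frame $e_1,\dots,e_{2m}$ such that $e_1,\dots,e_m$ span $F_0$, and $e_{m+i}(x)=\overline{e_i(x)}$.

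By Lemma \ref{lem:twistor}, we can choose twistor directions $r_1,\dots,r_{m^2}$ at $x$ forming a basis of $\Hom(F_{0,x},\bar F_{0,x})$. Extend the associated endomorphisms $R_i$ and curves $\ell_{r_i}$ by declaring them constant in the frame. The curves are compact. Hence they consist of admissible subspaces over the closure of a small coordinate disc $O$ around $x$, which we take disjoint from $B\cup D_*$. On $\bar O$ we can write
$$a_0=\Bigl(A+\sum_i c_iR_i\Bigr)d\bar z ,$$
where the $c_i$ are smooth functions and $A$ is a smooth endomorphism preserving $F_0$.

Cover the support of $a_0$ by discs $O_1,\dots,O_k$ of this kind, with $k\ge1$, and put $O_l':=O_l\setminus\bigcup_{l'<l}\bar O_{l'}$. These open sets are disjoint, and they cover the support up to a null set. Fix $m^2$ disjoint closed round discs of equal area $\theta$ in the interior of the unit square. In the coordinate of $O_l$, take the squares of the grid of side $1/j$ that lie in $O'_l$, and place a rescaled copy of these discs in each one. In a square with centre $y$, we modify $(F_0,a_0)$ as follows.
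\begin{itemize}
\item On the $i$-th disc, choose $c\ne0$ within $1/j$ of $-c_i(y)/\theta$. Apply Lemma \ref{lem:bubble} in the frame above, grafting in the direction $r_i$, and add $cR_i\,d\bar z$ to $a_0$.
\item On the rest of the square, keep $F_0$ and add $-(1-m^2\theta)^{-1}A\,d\bar z$ to $a_0$.
\end{itemize}
Elsewhere we change nothing. Call the result $(F_j,a_j)$.

By Lemma \ref{lem:bubble}, and since $A$ preserves $F_0$, the operator $\delbar+a_j$ preserves $F_j$. The forms $a_j$ are uniformly bounded. Their averages over the squares tend to $0$ uniformly, and the part of $O_l'$ outside the squares has area tending to $0$. Hence $a_j\to0$ weakly. The values of $F_j$ are values of $F_0$ or lie on the finitely many compact families of curves $\ell_{r_i}$. Each graft lowers the degree by two, and the number of grafts tends to infinity.

\smallskip
{\em Step 2: Correction terms.}
Let $\mathcal W$ be the space of $W^{1,4}$ sections of $\End\cV$ vanishing on $P$, and let $L^4$ denote the space of $\End\cV$-valued $(0,1)$-forms of that class. The operator $\delbar\colon\mathcal W\to L^4$ is Fredholm. Under the pairing $\int_C\operatorname{tr}(\phi\wedge h)$, the annihilator of its image is
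$$\mathcal H:=H^0\bigl(C,\Omega^1_C(P)\otimes\End\cV\bigr).$$

Work in the flat trivialization over $D_*$, where $F_0$ is constant. Let $\mathcal S$ consist of the constant endomorphisms that preserve $F_0$, together with the endomorphisms $R$ associated with twistor directions. By Lemma \ref{lem:twistor}, $\mathcal S$ spans all endomorphisms. By the identity theorem, the functionals
$$\phi\mapsto\operatorname{tr}\Bigl(\frac{\phi}{dz}(y)\,S\Bigr),\qquad y\in\operatorname{int}D_*,\quad S\in\mathcal S,$$
span $\mathcal H^*$. Choose a basis among them, given by pairs $(y_1,S_1),\dots,(y_d,S_d)$. Linear independence is an open condition, so we may assume that the $y_k$ are distinct. Take disjoint closed round discs $D_k\subset\operatorname{int}D_*$ centred at $y_k$, and put
$$h_\xi:=\sum_{k=1}^d\xi_k\,\mathbf 1_{D_k}S_k\,d\bar z,\qquad\xi\in\C^d .$$
By the mean value property, these forms induce all of $\mathcal H^*$. Therefore
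$$\mathcal W\oplus\C^d\to L^4,\qquad(v,\xi)\mapsto\delbar v-h_\xi$$
is surjective. Let $G$ be a bounded right inverse.

For every $\xi$, the operator $\delbar+a_j+h_\xi$ preserves a Lipschitz subbundle $F_{j,\xi}$. It is obtained from $F_j$ by grafting on those $D_k$ for which $\xi_k\ne0$ and $S_k$ comes from a twistor direction. We have $F_{j,\xi}=F_0$ over $B$ and $\deg F_{j,\xi}\le\deg F_j$. Over $C'$, the values of $F_{j,\xi}$ lie in a compact set of admissible subspaces that is independent of $j$ and $\xi$.

\smallskip
{\em Step 3: Change of gauge.}
We solve
\begin{equation}\label{eq:gauge}
\delbar v=(1+v)(a_j+h_\xi),\qquad(v,\xi)\in\mathcal W\oplus\C^d .
\end{equation}
It suffices to find a solution of
\begin{equation}\label{eq:fixed}
(v,\xi)=G(a_j)+G(va_j)+G(vh_\xi)
\end{equation}
in $C^{1/4}\oplus\C^d$, where $C^{1/4}$ is the space of H\"older sections of $\End\cV$. The inclusion $\mathcal W\subset C^{1/4}$ is compact, so $G$ is compact as a map to $C^{1/4}\oplus\C^d$. Hence $G(a_j)\to0$.

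The norm of the linear map $v\mapsto G(va_j)$ also tends to $0$. Indeed, if $v_j$ is bounded in $C^{1/4}$, then every subsequence has a uniformly convergent subsequence. So $v_ja_j\to0$ weakly in $L^4$, and $G(v_ja_j)\to0$.

The last term of \eqref{eq:fixed} is a bounded bilinear expression independent of $j$. By the contraction principle, for large $j$ there is a solution $(v_j,\xi_j)$, and it tends to $0$ in $C^{1/4}\oplus\C^d$.

Put $g:=1+v_j$ and $F:=g\,F_{j,\xi_j}$. For large $j$, the endomorphism $g$ is invertible. By \eqref{eq:gauge}, $\delbar(gf)=g(\delbar+a_j+h_{\xi_j})f$. So $F$ is a $W^{1,4}$ subbundle preserved by $\delbar$. Locally it is the graph of a $W^{1,4}$ matrix function annihilated by $\delbar$, hence it is holomorphic.

Since $g\to1$ uniformly, the compactness in Step 2 shows that $F$ is admissible over $C'$ for large $j$. Over $B$ we have $F=gF_0$, and $g=1$ on $P$. Finally, $\deg F\le\deg F_j\to-\infty$.
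\end{proof}

\section{Complex structures on torus fibrations}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $\pi\colon M\to C$ be a nodal torus fibration with fibres of dimension $2m\ge4$. Then $M$ admits a complex structure inducing its orientation. If there are no singular fibres, the structure can be chosen to make $\pi$ holomorphic for any given complex structure on the oriented surface $C$.
\end{theorem}

\begin{proof}
Fix a complex structure on $C$ for which the coordinates $q$ near $\Sigma$ are holomorphic on neighbourhoods of the discs $\{|q|\le1/2\}$. Let $B_0$ be the union of these discs. Choose a non-empty finite set $P\subset C\setminus B_0$, and for each $p\in P$ a complex structure on $V_p$ inducing the orientation of the fibre. Let $B$ be the union of $B_0$ and small discs around $P$. Choose a coordinate disc $D=\{|z|\le1\}$ disjoint from $B$.

\smallskip
{\em Step 1: Smooth description of $M$.}
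Over $B_0$, take the section given by $u=1$ and the origin of $T_0$. The complement of the interiors of $B_0$ and $D$ deformation retracts onto a graph containing $\partial B_0$, and the fibres are connected. So the section extends over $C\setminus\operatorname{int}D$. There is also a section over $D$. Along $\partial D$ the two differ by a loop in $T^{2m}$. After changing the second section, this loop is $\frac{\arg z}{2\pi}\lambda$ for some $\lambda\in\Lambda|_D$.

Thus $M$ is obtained from $V/\Lambda$ by inserting the models $\mathcal E\times T_0$ over $B_0$, and by regluing along $\partial D$ with this translation.

\smallskip
{\em Step 2: The period map.}
Near a point of $\Sigma$, choose a multivalued basis $\alpha,\gamma,\beta_1,\dots,\beta_{2m-2}$ of $\Lambda$ in which the periods of $\mathcal E\times T_0$ are
$$\Pi_0(\alpha)=(1,0),\qquad\Pi_0(\gamma)=\Bigl(\frac{\log q}{2\pi i},0\Bigr),\qquad\Pi_0(\beta_k)=(0,b_k^0)\quad\text{in }\C\times\C^{m-1}.$$
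The sections $\alpha$, $\tilde\gamma:=\gamma-\frac{\log q}{2\pi i}\alpha$ and $\beta_k$ form a single-valued frame of $V\otimes\mathcal O$ on the punctured disc. Using these frames, we extend $V\otimes\mathcal O$ to a holomorphic bundle $\cV$ on $C$. Then $\Pi_0$ extends to a holomorphic surjection $\cV\to\mathcal O^m$ over each disc.

Let $F_0$ be $\ker\Pi_0$ near $B_0$. Near the other discs of $B$, let it be constant and given by the chosen complex structures. The admissible subspaces inducing a given orientation form the simply connected space $\mathrm{GL}^+(2m,\R)/\mathrm{GL}(m,\C)$. So $F_0$ extends to a smooth subbundle that is admissible over $C\setminus\Sigma$. Let $F$ be given by Theorem \ref{thm:runge}, very close to $F_0$ over $B$, and put $Q:=\cV/F$.

\smallskip
{\em Step 3: The singular fibres.}
On a disc of $B_0$, choose a constant complement of $F_0$ containing $\alpha$. Project onto it along $F$, and then apply $\Pi_0$. This gives a holomorphic surjection $\Pi$ with kernel $F$, and
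$$\Pi(\alpha)=(1,0),\qquad\Pi(\gamma)=\Bigl(\frac{\log q}{2\pi i}+\epsilon_0,\,b_0\Bigr),\qquad\Pi(\beta_k)=(\epsilon_k,\,b_k^0+b_k).$$
Here the $\epsilon_k$ and $b_k$ are holomorphic functions of $q$, uniformly small on $|q|\le1/2$. Let $\Z^{2m-1}$ act on $\cT\times\C^{m-1}$, over this disc, through the commuting automorphisms
$$(u,w)\mapsto(qe^{2\pi i\epsilon_0}u,\;w+b_0),\qquad(u,w)\mapsto(e^{2\pi i\epsilon_k}u,\;w+b_k^0+b_k).$$

For $q\ne0$, put $\mu:=(\log|u|/\log|q|,\,w)\in\R\times\C^{m-1}$. The generators translate $\mu$ by vectors depending only on $q$. These vectors are uniformly close to the real basis $(1,0),(0,b_k^0)$, because $|\log|q||\ge\log2$. In particular $\Pi(\Lambda)$ is a lattice, so $F$ is admissible over the punctured disc.

The compact sets $\{|x_j|\le1,\ |y_j|\le1,\ |q|\le1/2\}$ form a locally finite cover of $\cT$ over the disc. For $q\ne0$ they are given by $j\le\log|u|/\log|q|\le j+1$. So a subset of $\{q\ne0\}$ is relatively compact in $\cT\times\C^{m-1}$ exactly when $\mu$ is bounded on it. Since $\{q\ne0\}$ is dense, the action is properly discontinuous and cocompact. It is free, because the group has no torsion. The quotient $Y$ is thus a compact complex manifold with boundary, and over the punctured disc it equals $Q/\Lambda$.

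The same construction applies, with uniform estimates, to $(1-\tau)\Pi_0+\tau\Pi$ for $\tau\in[0,1]$. It gives a smooth proper family of manifolds with boundary, trivialized near the boundary by the identification with $V/\Lambda$. By Ehresmann's theorem, $Y$ is diffeomorphic to the part of $\mathcal E\times T_0$ over $|q|\le1/2$, by a map that is the identity of $V/\Lambda$ near the boundary.

\smallskip
{\em Step 4: Gluing.}
Now $F$ is admissible over all of $C\setminus\Sigma$. It induces the right orientation, since it does so over $P$. Flat sections of $V$ give holomorphic sections of $Q$. Hence $Q/\Lambda\simeq V/\Lambda$ is a holomorphic family of complex tori over $C\setminus\Sigma$.

Complete this family by the manifolds $Y$ of Step 3. Then remove the fibre over $z=0$, and glue $(Q/\Lambda)|_D$ back over the punctured disc using translation by $\frac{\log z}{2\pi i}\lambda$. This is a single-valued holomorphic section of $Q/\Lambda$, equal to $\frac{\arg z}{2\pi}\lambda$ on $\partial D$. The result is a compact complex manifold $X$. By Steps 1 and 3 it is diffeomorphic to $M$, preserving orientation. If $\Sigma$ is empty, the diffeomorphism commutes with the projections to $C$.
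\end{proof}

We record two features of the construction for later use.
\begin{enumerate}
\item[(a)] Near the fibre over $p\in P$, the manifold $X$ is $Q/\Lambda$, and this fibre has the prescribed complex structure. The zero section and the translations by flat sections of $V$ are holomorphic there.
\item[(b)] If $\Sigma$ is empty and $\pi$ has a section, we can take $\lambda=0$, so that $X=Q/\Lambda$. In this case $\deg Q=-\deg F$ can be made arbitrarily large.
\end{enumerate}

\section{Applications}\label{sec:appl}

\subsection{Metric and cohomological properties of the new structures}

We use Michelsohn's criterion \cite{Mi}: a compact complex manifold is balanced if and only if no non-zero positive $(1,1)$-current on it has the form $\partial\bar S+\delbar S$. The next lemma is an instance of her results on fibrations over curves, and we include the proof.

\begin{lemma}\label{lem:balanced}
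In the situation of {\rm(b)}, the manifold $X=Q/\Lambda$ admits a balanced metric.
\end{lemma}

\begin{proof}
Let $\nu$ be an area form on $C$. Let $\eta$ be a Hermitian form on $X$ whose restriction to each fibre is translation invariant. Then the $(m,m)$-form $\pi^*\nu\wedge\eta^{m-1}$ is closed.

Suppose that $T=\partial\bar S+\delbar S$ is positive and non-zero. It pairs to zero with this form. By positivity, $T=f\,\pi^*\nu$ for a non-negative distribution $f$. The equation $\partial\delbar T=0$ implies that $f$ is annihilated by the fibrewise Laplacian. So $f$ is constant along the fibres, and $T$ is the pull-back of a non-zero measure on $C$.

Thus $T$ differs from a positive multiple of $\pi^*\nu$ by a $\partial\delbar$-exact current. Aeppli cohomology is the same for currents and for forms. Hence $\pi^*\nu=\partial\bar S'+\delbar S'$ for a smooth $(1,0)$-form $S'$. Restricting to the zero section shows that $\nu$ is exact, a contradiction.
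\end{proof}

\begin{theorem}\label{thm:ot}
The smooth manifold underlying an Oeljeklaus-Toma manifold of type $(2,t)$ carries infinitely many deformation classes of complex structures that admit balanced metrics and fibre holomorphically over an elliptic curve. Their Hodge number $h^{0,1}$ is unbounded.
\end{theorem}

\begin{proof}
Recall that $X(K,U)=(\mathbb H^2\times\C^t)/(\mathcal O_K\rtimes U)$, where $\mathcal O_K$ acts by translations and $U$ by multiplication. The image of $U$ under the logarithms of the two real embeddings is a lattice in $\R^2$. So the map
$$(w_1,w_2,z)\mapsto(\log\operatorname{Im}w_1,\ \log\operatorname{Im}w_2)$$
induces an affine torus bundle over a $2$-torus $C$, with fibre $(\R^2\times\C^t)/\mathcal O_K$ of dimension $2t+2\ge4$. The monodromy has determinant one, because the elements of $U$ have norm one. The locus $\operatorname{Re}w_1=\operatorname{Re}w_2=0$, $z=0$ is a section.

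Make $C$ into an elliptic curve. Theorem \ref{thm:main} and (b) give complex structures $X=Q/\Lambda$ with $k:=\deg Q$ arbitrarily large. They are balanced by Lemma \ref{lem:balanced}.

The class $c_1(X)=\pi^*c_1(Q)$ is $k$ times the class of a fibre. The latter is primitive modulo torsion, since there is a section. So for $k>0$ the divisibility of $c_1(X)$ modulo torsion is $k$, and different values of $k$ give different deformation classes.

Finally, $R^1\pi_*\mathcal O_X=F^*$ has degree $k$. The Leray spectral sequence and Riemann-Roch give $h^{0,1}(X)\ge1+k$.
\end{proof}

Since $b_1=2$, the Fr\"olicher spectral sequence of $X$ does not degenerate at $E_1$ once $k\ge2$. Balanced metrics are strongly Gauduchon. This accounts for the last column of Table \ref{table}.

\subsection{Nilmanifolds}

\begin{theorem}\label{thm:nil}
Every six-dimensional nilmanifold with metabelian Lie algebra is a complex manifold. In every even dimension $\ge6$ there are nilmanifolds that admit complex structures but no invariant one.
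\end{theorem}

\begin{proof}
Let $\Gamma\backslash G$ be a nilmanifold of even dimension $\ge6$, and let $\mathfrak g$ be the rational Lie algebra determined by $\Gamma$. Suppose that $\mathfrak g$ has an abelian subalgebra $\mathfrak a$ of codimension two containing $\mathfrak d:=[\mathfrak g,\mathfrak g]$. Put $A:=\exp(\mathfrak a\otimes\R)$. Then $\Gamma\backslash G\to\Gamma A\backslash G$ is an affine torus bundle over $T^2$ with unipotent monodromy, and Theorem \ref{thm:main} applies.

We find such an $\mathfrak a$ when $\dim\mathfrak g=6$ and $\mathfrak d$ is abelian. We have $\dim\mathfrak d\le4$, and the cases $\dim\mathfrak d\in\{0,4\}$ are clear. Let $\mathfrak c$ be the centralizer of $\mathfrak d$. Then $\mathfrak g/\mathfrak c$ is a space of commuting nilpotent endomorphisms of $\mathfrak d$. So it has dimension at most $2$, $1$, $0$ when $\dim\mathfrak d$ is $3$, $2$, $1$, respectively.
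\begin{itemize}
\item If $\dim\mathfrak d=3$, add to $\mathfrak d$ any vector of $\mathfrak c\setminus\mathfrak d$.
\item If $\dim\mathfrak d=2$, choose a three-dimensional subspace $E\subset\mathfrak c/\mathfrak d$. The bracket $\wedge^2E\to\mathfrak d$ has a non-zero kernel, and every element of $\wedge^2E$ is decomposable. This gives two independent commuting vectors to add to $\mathfrak d$.
\item If $\dim\mathfrak d=1$, the bracket is an alternating form on the five-dimensional space $\mathfrak g/\mathfrak d$. Take the preimage of a three-dimensional isotropic subspace.
\end{itemize}

For the last assertion, take the filiform algebra of dimension $2n\geq6$ with non-zero brackets $[e_1,e_i]=e_{i+1}$ for $2\le i<2n$, and take $\mathfrak a=\mathfrak d$. Filiform Lie algebras admit no complex structure \cite{GR}.
\end{proof}

In the notation of \cite{Sa}, the two six-dimensional algebras that are not covered are
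$$(0,0,12,13,14,34+52)\quad\text{and}\quad(0,0,12,13,14+23,34+52).$$

\subsection{Products of four-manifolds with a torus}

By an \emph{achiral fibration} we mean a genus-one Lefschetz fibration $N\to C$ on a closed oriented four-manifold, with critical points of either sign. We require distinct critical values and essential vanishing cycles. We use three standard facts; see \cite[Chapters 3 and 8]{GS} and \cite{Ma}.
\begin{itemize}
\item A neighbourhood of a singular fibre is fibre-preservingly diffeomorphic to $\mathcal E$. The map preserves the orientation of the base. It preserves or reverses that of the total space according to the sign of the critical point.
\item The sphere $S^4$ has an achiral fibration over $S^2$, with one critical point of each sign.
\item The elliptic surface $E(2k)$, $k\geq1$, is simply connected and spin, with $\sigma=-16k$ and $\chi=24k$. It has such a fibration with $24k$ positive critical points.
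\end{itemize}

\begin{lemma}\label{lem:achiral}
If $N$ has an achiral fibration, then $\bigl(N\,\#\,a\,\C\PP^2\,\#\,b\,\overline{\C\PP}{}^2\bigr)\times T^2$ is complex for all $a,b\ge0$.
\end{lemma}

\begin{proof}
The inclusion of the affine group of $T^2$ in its diffeomorphism group is a homotopy equivalence \cite{EE}. So the affine structures of the local models extend to the whole smooth part of $N\to C$.

Consider $N\times T^2\to C$. At a positive critical point, give the factor $T^2$ a complex structure inducing its orientation. At a negative one, give it a complex structure inducing the opposite orientation. In both cases the local identification with $\mathcal E\times T_0$ preserves orientation. Hence $N\times T^2\to C$ is a nodal torus fibration with $m=2$.

Run the proof of Theorem \ref{thm:main} with sections whose $T^2$-component is zero, and with $P$ containing $a+b$ chosen points. At each of these points, prescribe a product complex structure on the fibre $T^2\times T^2$. At $b$ of them, let both factors be positively oriented. At the other $a$, let both be negatively oriented. Either choice induces the orientation of the fibre.

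For such a point $p$, let $n_p\in N$ be the value of the section. By (a), $Z_p:=\{n_p\}\times T^2$ is a complex curve in $X$, and the translations of $T^2$ act holomorphically near it. So its normal bundle is $Z_p\times T_{n_p}N$, with a constant complex structure. This structure induces the orientation of $N$ at the $b$ points and the opposite orientation at the $a$ points.

The smooth type of a blow-up depends only on the centre and on the complex structure of its normal bundle. Blowing up all the $Z_p$ therefore gives the required manifold.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $N$ be simply connected and spin, with an achiral fibration that has a critical point. Then there is another such manifold $N'$ with $\sigma(N')=\sigma(N)$ and $\chi(N')=\chi(N)+2$.
\end{lemma}

\begin{proof}
Let $D^2\times T^2\subset N$ be a neighbourhood of a regular fibre, and let $c\subset T^2$ be a vanishing cycle. Attach two $2$-handles to $D^2\times T^2$ along parallel copies of $c$, with framings $-1$ and $+1$ relative to the fibre. The result $W$ fibres over the disc with two critical points of opposite signs.

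The two Dehn twists cancel by an isotopy supported near $c$. So there is a fibre-preserving diffeomorphism $\partial W\to\partial D^2\times T^2$ that is the identity near one fibre and near a circle $\partial D^2\times\{\mathrm{pt}\}$. Use it to replace $D^2\times T^2$ by $W$, and call the result $N'$.

Clearly $\chi(N')=\chi(N)+2$. By van Kampen's theorem, $\pi_1(N')$ is a quotient of $\pi_1(N)$. The group $H_2(W)$ is generated by the fibre and by the sphere formed from the two cores, and its intersection form vanishes. So $\sigma(N')=\sigma(N)$ by Novikov additivity.

Since $c$ is a vanishing cycle in $N$, the spin structure of $N$, restricted to $D^2\times T^2$, extends over a handle attached along $c$ with framing $\pm1$. Only the parity of the framing matters, so it extends over $W$. The two spin structures on the boundary $3$-torus agree near the fibre and the circle above, which generate its first homology. Hence $N'$ is spin.
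\end{proof}

\begin{theorem}\label{thm:four}
Let $N$ be a closed simply connected smooth four-manifold. Assume that $N$ is not spin, or that $3|\sigma(N)|\le2\chi(N)$. Then $N\times T^2$ is a complex manifold.
\end{theorem}

\begin{proof}
Closed simply connected smooth four-manifolds with isomorphic intersection forms are h-cobordant \cite{Wa}. Their products with $S^1$ are then diffeomorphic, by the s-cobordism theorem and the vanishing of the Whitehead group of $\Z$. So it suffices to treat one manifold for each intersection form.

If $N$ is not spin, its form is odd. It is diagonalizable, by the classification of indefinite unimodular forms or, in the definite case, by Donaldson's theorem \cite{Do83}. Lemma \ref{lem:achiral}, applied to $S^4$, covers all these forms.

Let $N$ be spin. Choose the orientation so that $\sigma\le0$. By Rokhlin's theorem, $\sigma=-16k$ with $k\geq0$, and $\chi$ is even. The hypothesis says that $\chi\ge24k$. The form is therefore zero or indefinite, and it is determined by $\sigma$ and $\chi$. Start from $S^4$ if $k=0$, and from $E(2k)$ if $k\ge1$. Repeated use of Lemma \ref{lem:pair} gives a simply connected spin manifold with an achiral fibration and with the same $\sigma$ and $\chi$ as $N$. Now apply Lemma \ref{lem:achiral} with $a=b=0$.
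\end{proof}

\end{document}
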